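\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\FD}{\operatorname{FD}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Finitely generated fields and rationality]{Isomorphism of finitely generated fields and rationality of varieties}
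\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that no algorithm decides whether two finitely generated fields are isomorphic, and that no algorithm decides whether an algebraic variety is rational. Let $W$ be the halting set. In each sufficiently large dimension, we compute varieties $X_e$ over $\Q$ such that $X_e$ is rational over $\Q$ when $e\in W$, while $X_e$ is not even retract rational over $\C$ when $e\notin W$. Thus rationality, stable rationality, retract rationality, and birational equivalence are undecidable, over $\Q$ and over $\Qbar$. Isomorphism of finitely generated fields is also undecidable in every odd characteristic. We use a finitely generated subfield of the henselization of a rational function field, together with an intersection of quadrics that is rational if a given system of quadratic forms has a zero, and has no point otherwise.
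\end{abstract}

\section{Introduction}
\label{sec:intro}

A field of finite transcendence degree can carry an infinite amount of information. For the class $\FD_d$ of fields of characteristic $0$ and transcendence degree $d\geq 1$, Ho, Knight, and Miller \cite{HKM} showed that the isomorphism relation is complete effective $\Sigma_3$. A \emph{finitely generated} field, on the other hand, is described by finitely many polynomials, so for these fields we may ask whether there is an algorithm for isomorphism. Such a field is the function field of a variety, and isomorphism of the fields is birational equivalence of the varieties. The best known special case is the \emph{rationality problem}, which asks whether a given variety is birational to projective space. There is an easy upper bound on the complexity.

\begin{prop}
\label{prop:upper}
Isomorphism of finitely generated fields is $\Sigma^0_1$. So are birational equivalence and rationality of varieties, over $\Q$ and over $\Qbar$.
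\end{prop}

\begin{proof}
An isomorphism and its inverse are given by finitely many rational expressions in the generators. We search through these expressions, and we test the required identities using Gr\"obner bases.
\end{proof}

Whether these problems are decidable has been open; see Poonen \cite{P08,P14} and Truong \cite{Tr}. There are algorithms in low dimension. Number fields can be compared by factoring polynomials, and Castelnuovo's criterion settles rationality for surfaces over $\Qbar$. Truong showed that, in any dimension, we can decide whether there is a birational map of degree below a given bound. On the negative side, it is undecidable whether one variety embeds in another \cite{KC}, and whether some automorphism takes a given point into a given subvariety \cite{P11}. The result closest to ours is the negative solution of Hilbert's tenth problem over $\C(t_1,t_2)$ \cite{KR}, which may be stated as follows.

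\begin{thm}[Kim--Roush]
\label{thm:KR}
No algorithm decides whether a given rational map of complex varieties $X\dashrightarrow\PP^2$ has a rational section.
\end{thm}

There are two obstacles to passing from sections to birational equivalence. A section does not usually make the generic fiber rational, and the lack of a section does not usually make the total space irrational. We overcome both. Throughout the paper, $W\subseteq\N$ is the halting set.

\begin{thm}
\label{thm:main}
There is a number $d_0$ such that for each $d\geq d_0$, some algorithm produces from $e\in\N$ a geometrically integral $\Q$-variety $X_e$ of dimension $d$ with the following properties.
\begin{enumerate}
\item If $e\in W$, then $X_e$ is rational over $\Q$.
\item If $e\notin W$, then $X_e$ is not retract rational over any field of characteristic $0$. In particular, it is not stably rational over $\C$.
\end{enumerate}
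\end{thm}

So, we cannot decide whether a finitely generated field is isomorphic to the fixed field $\Q(T_1,\ldots,T_d)$, or whether a variety is rational over $\C$. To our knowledge, birational equivalence was not previously known to be undecidable over any ground field. We use Hilbert's tenth problem only over $\Z$, and not the recently announced solution over $\Q$ \cite{OAI}.

One step of our proof resembles the embedding of $\FD_d$ in $\FD_{d+1}$ in \cite[\S5]{HKM}. The map $K\mapsto K(w)$ does not work there, because $K(w)$ need not determine $K$ \cite{BCSS}. Ho, Knight, and Miller pass to the henselization of $K(w)$. This is large enough to be rigid, in the sense that it determines its valuation, and small enough that the residue field is still $K$. The henselization is not finitely generated. However, when $K$ is a rational function field, a finite extension $L$ of $K(w)$ inside the henselization already has the two properties that we need. Since the residue field is $K$, homogeneous equations with no zero in $K$ have none in $L$. Since $L$ is the function field of a product of elliptic curves, it can be recovered from any purely transcendental extension of it.

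In Section \ref{sec:background}, we recall the notions of rationality and a lemma on specialization. In Section \ref{sec:forms}, we code $W$ by systems of quadratic forms. In Section \ref{sec:quadrics}, we remove the first obstacle, turning a zero of the system into a rational parametrization. In Section \ref{sec:hensel}, we construct $L$, and we obtain undecidability for fields of odd characteristic. In Section \ref{sec:main}, we use $L$ to remove the second obstacle, and we prove Theorem \ref{thm:main}. Section \ref{sec:complete} gives consequences and questions.

\section{Rationality and $R$-equivalence}
\label{sec:background}

A \emph{presentation} of a finitely generated field is a finite set of polynomials over the prime field that generates a prime ideal. The field presented is the fraction field of the quotient ring. Varieties are also given by their equations.

\begin{defn}
Let $X$ be a geometrically integral variety over an infinite field $k$.
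\begin{enumerate}
\item $X$ is \emph{rational} if $k(X)$ is purely transcendental over $k$.
\item $X$ is \emph{stably rational} if $X\times\Aff^m$ is rational for some $m$.
\item $X$ is \emph{retract rational} \cite{Sa} if there are dense open sets $X^\circ\subseteq X$ and $U\subseteq\Aff^m$, and morphisms $X^\circ\to U\to X$ whose composite is the inclusion.
\end{enumerate}
\end{defn}

If $X\times\Aff^m$ is retract rational, then so is $X$, as we see by restricting to $X\times\{a\}$ for a general $a\in k^m$. Thus (1) implies (2), and (2) implies (3). If a $\Q$-variety is retract rational over some field of characteristic $0$, then it is retract rational over a number field. Indeed, the data in (3) are defined over a finitely generated $\Q$-algebra, and we may specialize them at a general maximal ideal.

\begin{defn}[Manin]
Let $Y$ be a projective scheme over a field $\kappa$. Two points of $Y(\kappa)$ are \emph{directly linked} if both lie in $\gamma(\PP^1(\kappa))$ for some $\kappa$-morphism $\gamma:\PP^1\to Y$. The equivalence relation that this generates is \emph{$R$-equivalence}.
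\end{defn}

The next lemma is due to Koll\'ar \cite{Ko04} and Madore \cite{Ma}. We include the proof, since we need the lemma with no smoothness hypothesis.

\begin{lem}[Koll\'ar, Madore]
\label{lem:special}
Let $\Lambda$ be a discrete valuation ring with residue field $\kappa$, and let $\X$ be a projective $\Lambda$-scheme. If two points of the generic fiber are directly linked, then their reductions are $R$-equivalent in $\X_\kappa$.
\end{lem}

\begin{proof}
The linking curve is a rational map $\PP^1_\Lambda\dashrightarrow\X$. It becomes a morphism $S\to\X$ after finitely many blow-ups of closed points \cite[Theorem 9.2.7]{Liu}, and the two points come from sections of $S$. So, it is enough to show that all $\kappa$-points of $S_\kappa$ are $R$-equivalent.

This is true for $\PP^1_\Lambda$. Suppose it is true for $S$, and let $S'\to S$ be the blow-up of a closed point. Every nonconstant morphism $\PP^1_\kappa\to S_\kappa$ lifts to $S'_\kappa$. Two distinct $\kappa$-points of $S'$ with the same image lie on the exceptional curve. In this case the center is a $\kappa$-point, and the exceptional curve is $\PP^1_\kappa$. Hence, the statement is true for $S'$.
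\end{proof}

\section{From the halting set to quadratic forms}
\label{sec:forms}

From now on, $p$ is a fixed odd prime, and $t=(t_0,\ldots,t_8)$ is a tuple of indeterminates. A system $q=(q_1,\ldots,q_r)$ of quadratic forms in $n$ variables is \emph{isotropic} over a field $K$ if the forms have a common zero in $K^n\setminus\{0\}$. Otherwise, it is \emph{anisotropic}.

\begin{thm}
\label{thm:forms}
There are numbers $n$ and $r\geq 4$, and an algorithm that produces from $e\in\N$ a system $q$ of $r$ quadratic forms in $n$ variables over $\Z[t]$, each nonzero modulo $p$, with the following properties.
\begin{enumerate}
\item If $e\in W$, then $q$ is isotropic over $\Q(t)$ and over $\F_p(t)$.
\item If $e\notin W$, then $q$ is anisotropic over $\Fbar(t)$.
\end{enumerate}
\end{thm}

This is a variant of Theorem \ref{thm:KR} in which the equations are homogeneous, and the two cases are treated in different characteristics. Coding integers by points of an elliptic curve goes back to Denef \cite{De}. Coding multiplication by a quadratic form on a product of elliptic curves is the idea of Kim and Roush. We use larger Pfister forms, as Pop \cite{Pop} and Poonen \cite{P07} did to detect algebraic dependence. The proof occupies the whole section.

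\subsection{Coding integers}

Let $\OO$ be the localization of $\Z[t]$ at the prime ideal $(p)$. This is a discrete valuation ring. Let $E$ be the elliptic curve
$$v^2=u^3+u^2+t_0.$$
It has good reduction over $\OO$, and its $j$-invariant is $-256/(t_0(4+27t_0))$. The reduction of $j$ is transcendental over $\F_p$. By Deuring's theorem \cite[\S22]{Mu}, the reduction of $E$ therefore has geometric endomorphism ring $\Z$.

Regard $t_1,\ldots,t_8$ as the elementary symmetric functions of new indeterminates $u_1,\ldots,u_8$, and put
$$\OO'=\OO[u_1,\ldots,u_8,v_1,\ldots,v_8],\qquad v_j^2=u_j^3+u_j^2+t_0.$$
The ring $\OO'$ is free of rank $2^8\cdot 8!$ over $\OO$. For a field $k$ of characteristic $0$ or $p$, the ring $M_k=k(t)\otimes_\OO\OO'$ is the function field of $E^8$ over $k(t_0)$. It is Galois over $k(t)$. Thus, $\OO'$ is \'etale over $\OO$. The Galois group acts on $\OO'$, and it acts on the points $P_j=(u_j,v_j)\in E(\OO')$ by signed permutations. We also need the finite \'etale algebra $\OO''=\OO'[I]/(I^2+1)$.

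Let $S$ be a finite \'etale $\OO$-algebra, and let $Y$ be a projective $\OO$-scheme. The Weil restriction $\Res_SY$ is a projective $\OO$-scheme whose points in an $\OO$-algebra $T$ are the points of $Y$ in $T\otimes_\OO S$; see \cite[\S7.6]{BLR} and \cite[\S A.5]{CGP}. Let $\A=\Res_{\OO'}E$. Then $\A(k(t))=E(M_k)$, each $P_j$ lies in $\A(\OO)$, and the Galois group acts on the group scheme $\A$. Let $\iota$ change the sign of $P_1$ alone, let $\sigma_j$ exchange $P_1$ and $P_j$ (with $\sigma_1=1$), and define endomorphisms of $\A$ by
$$\pi_j=\sigma_j\circ(1-\iota)\qquad(1\leq j\leq 8).$$
Note that $\pi_j(mP_1)=2mP_j$ for $m\in\Z$.

Suppose $k=\Fbar$. A point $\alpha\in E(M_k)$ is a rational map $E^8\dashrightarrow E$ over $k(t_0)$, so it is the sum of a constant and a homomorphism. Since the endomorphism ring is $\Z$, the homomorphism is an integer combination of the $P_j$. Let $m(\alpha)$ be the coefficient of $P_1$. Then
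\begin{equation}
\label{eq:pi}
\pi_j\alpha=2\,m(\alpha)P_j\qquad(1\leq j\leq 8).
\end{equation}

\subsection{Coding multiplication}

For a point $\beta=(\beta_1,\ldots,\beta_8)$ of $E^8$, let $(\xi_j:\eta_j)\in\PP^1$ be the image of $\beta_j$ under the morphism $u=\xi/\eta:E\to\PP^1$. Let $\QQ\subseteq E^8\times\PP^{255}$ be the closed subscheme given by
\begin{equation}
\label{eq:pfister}
\sum_{J\subseteq\{1,\ldots,8\}}\Bigl(\prod_{j\in J}\xi_j\prod_{j\notin J}\eta_j\Bigr)T_J^2=0.
\end{equation}

\begin{lem}
\label{lem:mult}
Let $m,m',m''\in\Z$, and for $l=1,\ldots,4$, put
$$\beta_{2l-1}=2mP_{2l-1}+2P_{2l},\qquad \beta_{2l}=2m''P_{2l-1}+2m'P_{2l}.$$
\begin{enumerate}
\item If $m''=mm'$, then $\QQ$ has a point above $\beta$ in $M_\Q(\sqrt{-1})$.
\item If $m''\neq mm'$, then $\QQ$ has no point above $\beta$ in $M_{\Fbar}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $\beta_{2l}=m'\beta_{2l-1}$. So, $\beta$ is defined over the field $H$ generated by $\sqrt{-1}$, $t_0$, and the coordinates of $\beta_1,\beta_3,\beta_5,\beta_7$. This field has transcendence degree at most $5$ over the totally imaginary field $\Q(\sqrt{-1})$. Hence, its $2$-cohomological dimension is at most $7$ \cite[II.4]{Se}.

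If some coefficient in \eqref{eq:pfister} is $0$, then there is an obvious zero. Otherwise, the form is a tensor product of eight nondegenerate binary forms, so it lies in $\mathcal I^8$, where $\mathcal I$ is the fundamental ideal of the Witt ring of $H$. Voevodsky's theorem \cite{Vo} gives $K^M_8(H)/2\cong H^8_{\mathrm{Gal}}(H,\Z/2)=0$. Since $K_8^M(H)/2$ maps onto $\mathcal I^8/\mathcal I^9$, the form lies in $\mathcal I^9$. By the Arason--Pfister theorem \cite[X.5.1]{Lam}, a nonzero anisotropic form in $\mathcal I^9$ has dimension at least $2^9$. Our form has dimension $2^8$, so it is isotropic.

(2) Let $\Omega$ be the algebraic closure of $\Fbar(t_0)$. We show that there is no point even in $\Omega(E^8)$. As a map $E^8\to E^8$, the tuple $\beta$ is given by an integer matrix with determinant $D\neq0$. The adjugate matrix gives an isogeny $\beta'$ with $\beta\circ\beta'=[D]$. Pulling back a zero of \eqref{eq:pfister} by $\beta'$, we would get a nontrivial solution in $\Omega(E^8)$ of
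\begin{equation}
\label{eq:pulled}
\sum_J\Bigl(\prod_{j\in J}f_j\Bigr)T_J^2=0,\qquad\text{where } f_j=u(DP_j).
\end{equation}

The function $u$ has a simple zero at $(0,\sqrt{t_0})$. At a preimage $Q$ of this point, $[D]$ has ramification index equal to its inseparable degree $\delta$ \cite[III.4.10]{Si}. This is a power of $p$, so it is odd. Expand functions at $(Q,\ldots,Q)$ as iterated Laurent series, with one local parameter from each factor. We obtain a valuation on $\Omega(E^8)$, with values in $\Z^8$, for which the value of $f_j$ is $\delta$ times the $j$-th unit vector. The nonzero terms in \eqref{eq:pulled} then have values that are distinct modulo $2$. Their sum cannot be $0$.
\end{proof}

\subsection{The system of forms}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Mat}, $W$ is Diophantine over $\Z$. Adding unknowns, we get a fixed finite system of equations in $m_1,\ldots,m_h$, each of the form
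$$m_a=1,\qquad m_a+m_b=m_c,\qquad\text{or}\qquad m_am_b=m_c,$$
such that $e\in W$ if and only if the system has an integer solution with $m_1=e$.

We define a projective $\OO$-scheme $V$. Its points consist of $\alpha_1,\ldots,\alpha_h\in\A$, together with one point of $\Res_{\OO''}\QQ$ for each multiplicative equation. They are subject to the following closed conditions.
\begin{itemize}
\item For an equation $m_a=1$, we require $\pi_1\alpha_a=2P_1$.
\item For an equation $m_a+m_b=m_c$, we require $\pi_1(\alpha_a+\alpha_b-\alpha_c)=0$.
\item For an equation $m_am_b=m_c$, we require that the corresponding point of $\QQ$ lie above $\beta$, where
$$\beta_{2l-1}=\pi_{2l-1}\alpha_a+2P_{2l},\qquad\beta_{2l}=\pi_{2l-1}\alpha_c+\pi_{2l}\alpha_b.$$
\end{itemize}
Let $V_e$ be the fiber of $\alpha_1:V\to\A$ over $eP_1$.

If $e\in W$, take an integer solution, and put $\alpha_a=m_aP_1$. By Lemma \ref{lem:mult}(1), this extends to a point of $V_e(\Q(t))$. Conversely, suppose that $V_e$ has a point in $k(t)$, where $k=\Fbar$. Note that $k(t)\otimes_\OO\OO''=M_k\times M_k$. By \eqref{eq:pi} and Lemma \ref{lem:mult}(2), the integers $m(\alpha_a)$ solve the system, and $m(\alpha_1)=e$. Thus, $e\in W$.

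It remains to describe $V_e$ by quadratic forms, uniformly in $e$. Fix projective embeddings of $V$ and $\A$ over $\OO$. The graph of $\alpha_1$ is cut out by finitely many bihomogeneous polynomials. Multiplying by monomials, we may suppose that all have the same degree $2\nu\geq4$ in the coordinates of $V$. After the $\nu$-th Veronese embedding, they are quadratic in these coordinates. We add the quadratic binomials that cut out the Veronese variety, and we clear denominators, which are prime to $p$. This finite list of polynomials does not depend on $e$.

Translation by $P_1$ is a fixed automorphism of $\A_{\Q(t)}$, given by finitely many polynomials. So, we can compute homogeneous coordinates for $eP_1$ that lie in $\Z[t]$ and are not all divisible by $p$. Substituting these in our list, we get quadratic forms over $\Z[t]$ that cut out $V_e$. To any form that is $0$ modulo $p$, we add one of the Veronese binomials. We repeat forms if needed to make $r\geq 4$. Neither step changes the zeros.

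Finally, a zero over $\Q(t)$ may be scaled so that it lies in $\Z[t]^n$ and is nonzero modulo $p$. It then gives a zero over $\F_p(t)$.
\end{proof}

\section{From quadratic forms to fields}
\label{sec:quadrics}

It is classical that an intersection of $r$ quadrics containing a linear space of dimension $r-1$ in suitably general position is rational, by projection from that space. We take $r$ copies of the variables of $q$, so that a single zero of $q$ gives such a space. We weight the copies by independent monomials, so that no zeros arise in any other way.

\begin{defn}
\label{defn:Y}
Let $B$ be a field of characteristic not $2$, and let $r\geq 4$. Let $q=(q_1,\ldots,q_r)$ be nonzero quadratic forms on $B^n$, let $\ell$ be a nonzero linear form on $B^n$,  and let $c=(c_1,\ldots,c_r)$ be nonzero elements of $B$. Take $n$-tuples of variables $\bx_1,\ldots,\bx_r$ and single variables $z_1,\ldots,z_r$. Then $Y(q,\ell,c)$ is the affine $B$-scheme given by
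\begin{equation}
\label{eq:Y}
z_i^2=\Delta_i,\qquad\text{where }\ \Delta_i=\ell(\bx_i)^2+\sum_{j=1}^r c_j\,q_i(\bx_j)\qquad(1\leq i\leq r).
\end{equation}
\end{defn}

\begin{lem}
\label{lem:integral}
The scheme $Y(q,\ell,c)$ is geometrically integral, of dimension $nr$.
\end{lem}

\begin{proof}
We may suppose that $B$ is algebraically closed. The quadratic form $\Delta_i$ is an orthogonal sum of blocks, one for each $\bx_j$. The blocks with $j\neq i$ are nonzero, so $\Delta_i$ has rank at least $3$, and it is an irreducible polynomial.

Suppose that $\Delta_i=b\Delta_{i'}$, where $b\in B$ and $i\neq i'$. A block with $j\neq i,i'$ shows that $q_i=bq_{i'}$. The block with $j=i$ then shows that $\ell^2=0$, which is false. Therefore, no nonempty product of distinct $\Delta_i$ is a square in $B(\bx)$, and their square roots generate a field of degree $2^r$. The coordinate ring of $Y(q,\ell,c)$ is free of rank $2^r$ over $B[\bx]$, so it embeds in this field.
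\end{proof}

\begin{prop}
\label{prop:rational}
If $q$ has a zero $\ba\in B^n$ with $\ell(\ba)\neq 0$, then $Y(q,\ell,c)$ is rational over $B$.
\end{prop}

\begin{proof}
Scale $\ba$ so that $\ell(\ba)=1$. We make the linear change of coordinates
$$\bx_j=\lambda_j\ba+\bx_j',\qquad z_i=\lambda_i+\mu_i,$$
where $\bx'_j\in\ker\ell$. Since $q_i(\ba)=0$, we have $q_i(\bx_j)=\lambda_jb_i(\bx_j')+q_i(\bx_j')$ for a linear form $b_i$. Equations \eqref{eq:Y} become
$$2\mu_i\lambda_i-\sum_j c_jb_i(\bx'_j)\lambda_j=\sum_jc_jq_i(\bx'_j)-\mu_i^2\qquad(1\leq i\leq r).$$
This is a system of $r$ linear equations in $\lambda_1,\ldots,\lambda_r$. Its determinant is a nonzero polynomial in $(\mu,\bx')$, since it equals $2^r\mu_1\cdots\mu_r$ when $\bx'=0$. The open subscheme of $Y(q,\ell,c)$ on which the determinant does not vanish is thus isomorphic to a nonempty open subset of the affine space with coordinates $(\mu,\bx')$. By Lemma \ref{lem:integral}, this subscheme is dense.
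\end{proof}

For the opposite direction, we compare leading monomials, as in \cite[\S4]{HKM}. The use of parity is the familiar argument of Springer for a single form over a valued field; see \cite[VI.1]{Lam}.

\begin{prop}
\label{prop:aniso}
Suppose that $q$ and $\ell$ have coefficients in a field $K$, and that $q$ is anisotropic over $K$. Let $s=(s_1,\ldots,s_r)$ be indeterminates. Then the only $K(s)$-point of $Y(q,\ell,s)$ is the origin.
\end{prop}

\begin{proof}
Suppose that there is another point. Since the equations are homogeneous, we may take its coordinates to be in $K[s]$. Some $\bx_j$ is nonzero, since otherwise $z=0$ as well.

Order the exponents in $\N^r$ lexicographically, and let $\epsilon_j$ be the exponent of $s_j$. The \emph{degree} of a nonzero vector of polynomials is the largest exponent occurring in it. If $\bx_j\neq0$, then the coefficient of its leading monomial is a nonzero vector in $K^n$, and this is not a zero of $q$. So, the vector $s_jq(\bx_j)\in K[s]^r$ has degree exactly $\epsilon_j+2\deg\bx_j$. For different $j$, these degrees are different modulo $2$. Let $\delta$ be the largest. Then $\sum_js_jq(\bx_j)$ has degree $\delta$, and $\delta\notin2\N^r$.

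Choose $i$ so that the $i$-th entry of this vector has degree $\delta$. If $\ell(\bx_i)\neq0$, then
$$\deg\ell(\bx_i)^2\leq2\deg\bx_i<\epsilon_i+2\deg\bx_i\leq\delta.$$
Hence, $\Delta_i$ has degree $\delta$, and it cannot equal $z_i^2$.
\end{proof}

\section{A finitely generated piece of the henselization}
\label{sec:hensel}

Fix $n$ and $r$ as in Theorem \ref{thm:forms}. Let $s=(s_1,\ldots,s_r)$ and $w$ be new indeterminates, and let $\theta_1,\ldots,\theta_N$, where $N=r+10$, be the list
$$w,\quad wt_0,\ \ldots,\ wt_8,\quad ws_1,\ \ldots,\ ws_r.$$
Let $k$ be $\F_p$ or $\Fbar$, and let $K=k(t,s)$. The $\theta_j$ are algebraically independent, and they generate $K(w)$ over $k$. Let $y_j$ be the square root of $1+\theta_j^4$ that lies in $1+wK[[w]]$.

\begin{defn}
We put $L_k=K(w)(y_1,\ldots,y_N)\subseteq K((w))$.
\end{defn}

Each $y_j$ comes from Hensel's lemma, so $L_k$ lies in the henselization of $K(w)$ for the $w$-adic valuation. It has degree $2^N$ over $K(w)$, and it is the function field of $C^N$, where $C$ is the genus one curve $Y^2=1+X^4$. From here on, $\ell$ is the linear form
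$$\ell(x_1,\ldots,x_n)=x_1+wx_2+\cdots+w^{n-1}x_n.$$
It does not vanish on any nonzero vector with entries in $\Q(t)$ or $\F_p(t)$.

\begin{lem}
\label{lem:L}\
\begin{enumerate}
\item For any field $H\supseteq k$, every $k$-embedding $L_k\to H(T_1,\ldots,T_m)$ has image in $H$.
\item Let $q$ be the system that Theorem \ref{thm:forms} gives for some $e\notin W$, reduced modulo $p$. Then the only $L_k$-point of $Y(q,\ell,s)$ is the origin.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By L\"uroth's theorem and induction on $m$, every point of $C$ in $H(T_1,\ldots,T_m)$ is defined over $H$. The field $L_k$ is generated over $k$ by the coordinates of the points $(\theta_j,y_j)$.

(2) Take another point, and multiply it by a power of $w$ so that its coordinates lie in $K[[w]]$ and are not all divisible by $w$. Setting $w=0$, we get a nonzero point of $Y(q,x_1,s)$ in the residue field $K=k(t)(s)$. Since $q$ is anisotropic over $k(t)$, this contradicts Proposition \ref{prop:aniso}.
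\end{proof}

This is already enough for the isomorphism problem in characteristic $p$.

\begin{thm}
\label{thm:charp}
For each odd prime $p$, there is a finitely generated field $F$ of characteristic $p$ such that the set of presentations of fields isomorphic to $F$ is $\Sigma^0_1$-complete.
\end{thm}

\begin{proof}
Let $L=L_{\F_p}$, and let $F=L(T_1,\ldots,T_{nr})$. Given $e$, compute $q$, and let $F_e$ be the function field of $Y(q,\ell,s)$ over $L$. We can compute a presentation of $F_e$. If $e\in W$, then $F_e\cong F$, by Proposition \ref{prop:rational}.

Conversely, let $\varphi:F_e\to F$ be an isomorphism. By Lemma \ref{lem:L}(1), we have $L\subseteq\varphi^{-1}(L)$. The two fields have the same transcendence degree, and $L$ is algebraically closed in $F_e$, by Lemma \ref{lem:integral}. So, they are equal. Then $F_e$ is purely transcendental over $L$, and the $L$-points of $Y(q,\ell,s)$ are Zariski dense. By Lemma \ref{lem:L}(2), $e\in W$.
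\end{proof}

\section{Rationality}
\label{sec:main}

We now prove Theorem \ref{thm:main}. We cannot simply work over a lift of $L_k$ to characteristic $0$, since then our varieties would never be rational. Instead, we work over a rational function field, and we arrange that $L_k$ appears after reduction modulo $p$.

This is an instance of the specialization method of Koll\'ar \cite{Ko95}, Voisin \cite{Voi}, and Colliot-Th\'el\`ene and Pirutka \cite{CTP}. The last of these papers includes a version for $R$-equivalence, and Totaro \cite{To} used reduction modulo a prime to rule out stable rationality over $\Qbar$. Degenerations whose components meet in an irrational variety are exploited by Nicaise and Ottem \cite{NO}. Our obstruction will be that the components meet in a scheme with no rational point over the relevant field.

\subsection{The varieties}

Let $y$ be one more indeterminate, and put
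$$g=\prod_{\pm}\Bigl(y\pm\sqrt{1+\theta_1^4}\pm\cdots\pm\sqrt{1+\theta_N^4}\Bigr)\in\Z[t,s,w,y],$$
where the product is over all $2^N$ choices of signs. In this section, $k=\Fbar$ and $L=L_k$. The $y_j$ are linearly independent over $K(w)$, and $p$ is odd, so the sums $\pm y_1\pm\cdots\pm y_N$ are distinct. Thus, $\bar y=y_1+\cdots+y_N$ generates $L$ over $K(w)$, and the reduction of $g$ is its minimal polynomial. In particular, $L$ is the fraction field of $k[t,s,w,y]/(g)$, and $\bar y$ and $-\bar y$ are distinct simple roots of the reduction of $g$. We define two points of $\Aff^{r+11}(L)$ by
$$\zeta^+=(t,s,w,\bar y),\qquad\zeta^-=(t,s,w,-\bar y).$$

Given $e$, let $q$ be the system from Theorem \ref{thm:forms}. Let $X_e$ be the affine $\Q$-scheme with coordinates $(t,s,w,y,\bx,z)$ that is defined by $g\neq0$ and
\begin{equation}
\label{eq:X}
z_i^2=\ell(\bx_i)^2+\Bigl(1-\frac pg\Bigr)\sum_{j=1}^rs_j\,q_i(\bx_j)\qquad(1\leq i\leq r).
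\end{equation}
It is finite and flat over the open set $g\neq0$ in the affine space with coordinates $(t,s,w,y,\bx)$. Over $\Q(t,s,w,y)$, it becomes $Y(q,\ell,c)$, where $c_j=(1-p/g)s_j$. By Lemma \ref{lem:integral}, $X_e$ is geometrically integral, of dimension
$$d_0=nr+r+11.$$
If $e\in W$, then Proposition \ref{prop:rational} shows that the function field of $X_e$ is purely transcendental over $\Q(t,s,w,y)$. So, $X_e$ is rational over $\Q$.

\subsection{The special fiber}

Suppose now that $e\notin W$. We take a projective model in which $p/g$ becomes a coordinate $\rho_1/\rho_0$. Let
$$\X\subseteq\PP^{r+11}\times\PP^1\times\PP^{nr+r-1}$$
be the following scheme over $\Z$. The first factor has affine coordinates $(t,s,w,y)$, the second has homogeneous coordinates $(\rho_0:\rho_1)$, and the third has homogeneous coordinates $(\bx:z)$. The equations are
\begin{align}
\rho_1g&=p\rho_0,\label{eq:model1}\\
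\rho_0\bigl(z_i^2-\ell(\bx_i)^2\bigr)&=(\rho_0-\rho_1)\sum_js_j\,q_i(\bx_j)\qquad(1\leq i\leq r),\label{eq:model2}
\end{align}
homogenized in the first factor. Putting $(\rho_0:\rho_1)=(g:p)$, we get a morphism $\psi$ from the open set $\bx\neq0$ of $X_e$ to $\X_\Q$.

Let $\Sigma$ be the set of points of $\X(L)$ whose first coordinate is $\zeta^+$.

\begin{lem}
\label{lem:trap}
The set $\Sigma$ is a union of $R$-equivalence classes of $\X(L)$.
\end{lem}

\begin{proof}
First, $\rho_1\neq0$ at each point of $\Sigma$. Indeed, if $\rho_1=0$, then \eqref{eq:model2} gives a nonzero $L$-point of $Y(q,\ell,s)$, contrary to Lemma \ref{lem:L}(2).

Now let $\gamma:\PP^1_L\to\X_L$ be a morphism that takes some $L$-point $a$ into $\Sigma$. Let $\OO_a\subseteq L(T)$ be the local ring of $\PP^1_L$ at $a$. The first coordinate of $\gamma$ is a point $\zeta\in\Aff^{r+11}(\OO_a)$, with value $\zeta^+$ at $a$. The coordinate $\rho_1$ does not vanish at $a$, and $p=0$ in $L$, so \eqref{eq:model1} gives $g(\zeta)=0$. Thus, $\zeta$ defines a homomorphism of $k$-algebras
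$$k[t,s,w,y]/(g)\to\OO_a.$$
Following this by evaluation at $a$, we get the inclusion of the left side in $L$. So, the homomorphism is injective, and it extends to a $k$-embedding $L\to L(T)$. By Lemma \ref{lem:L}(1), the image lies in $L$. This means that $\zeta$ is constant, equal to $\zeta^+$. Hence, $\gamma(\PP^1(L))\subseteq\Sigma$.
\end{proof}

Toward a contradiction, suppose that $X_e$ is retract rational over some field of characteristic $0$. Then it is retract rational over a number field $k_1$. Fix morphisms
$$X^\circ\to U\to X_{e,k_1}$$
that witness this. Localize the ring of integers of $k_1$ at a prime above $p$. By \cite[Theorem 29.1]{Mats}, followed by completion, this local ring is dominated by a complete discrete valuation ring $\Lambda$ with residue field $L$. Let $\mm$ be its maximal ideal, and let $\Phi\supseteq k_1$ be its fraction field.

\begin{lem}
\label{lem:lift}
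For each sign $\pm$, there is a point $a^\pm\in X^\circ(\Phi)$ at which $\bx\neq 0$, and whose coordinates $(t,s,w,y)$ lie in $\Lambda$ and reduce to $\zeta^\pm$.
\end{lem}

\begin{proof}
Let $\Theta$ be the set of tuples $(t,s,w,y,\bx)\in\Lambda^{d_0}$ such that $(t,s,w,y)$ reduces to $\zeta^\pm$, and
$$g\in p(1+\mm),\qquad \ell(\bx_i)\in1+\mm\quad(1\leq i\leq r).$$
This set is open in the $\mm$-adic topology. To see that it is nonempty, lift $t,s,w$ arbitrarily. Since $\pm\bar y$ is a simple root of the reduction of $g$, Hensel's lemma gives a lift $y$ with $g=p$. Take each $\bx_i$ to be $(1,0,\ldots,0)$. It follows that $\Theta$ is Zariski dense in $\Aff^{d_0}_\Phi$.

On $\Theta$, we have $1-p/g\in\mm$. So, the right side of \eqref{eq:X} lies in $1+\mm$, and it is a square in $\Lambda$. Thus, each point of $\Theta$ lifts to $X_e(\Phi)$. The complement of $X^\circ$ has dimension less than $d_0$, so its image in $\Aff^{d_0}$ cannot contain $\Theta$.
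\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have proved (1) for $d=d_0$. For (2), continue with the notation above. Take a line over $\Phi$ through the images of $a^+$ and $a^-$ in $U$. Mapping it to $X_e$, and then applying $\psi$, we get a rational curve in $\X_\Phi$. Since $\X$ is projective, this shows that $\psi(a^+)$ and $\psi(a^-)$ are directly linked. By Lemma \ref{lem:special}, their reductions are $R$-equivalent in $\X(L)$. The reduction of $\psi(a^+)$ is in $\Sigma$. The reduction of $\psi(a^-)$ is not, since $\zeta^-\neq\zeta^+$. This contradicts Lemma \ref{lem:trap}.

For $d>d_0$, we use $X_e\times\Aff^{d-d_0}$.
\end{proof}

\section{Completeness}
\label{sec:complete}

An isomorphism between fields of characteristic $0$ is the identity on $\Q$. So, Theorem \ref{thm:main} shows that the bound in Proposition \ref{prop:upper} is sharp, even when one of the two fields is fixed.

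\begin{cor}
For each $d\geq d_0$, the set of presentations of fields isomorphic to $\Q(T_1,\ldots,T_d)$ is $\Sigma^0_1$-complete. Hence, so is the isomorphism relation on presentations of finitely generated fields in $\FD_d$.
\end{cor}

\begin{cor}
\label{cor:rational}
Let $k$ be a field of characteristic $0$, and let $d\geq d_0$. For each of the following properties, no algorithm decides whether a given smooth projective geometrically integral $\Q$-variety of dimension $d$ has the property over $k$:
\begin{enumerate}
\item rationality,
\item stable rationality,
\item retract rationality.
\end{enumerate}
In particular, birational equivalence over $k$ is undecidable.
\end{cor}

\begin{proof}
Each property is a birational invariant, and it holds of $X_e$ just when $e\in W$. We find a smooth projective model of $X_e$ by searching through smooth projective varieties and birational maps. By Hironaka's theorem, the search ends.
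\end{proof}

In place of smooth varieties, we may use possibly singular hypersurfaces in $\PP^{d+1}$, since $z_1+\cdots+z_r$ generates the function field of $X_e$ over a rational function field. Truong's theorem \cite{Tr} on maps of bounded degree gives one more consequence.

\begin{cor}
Let $d\geq d_0$. There is no computable function that, given the equations of a rational projective variety $X$ of dimension $d$ over $\Qbar$, bounds the least degree of a birational map $\PP^d\dashrightarrow X$.
\end{cor}

\begin{proof}
Suppose that there is an algorithm, required to halt only when $X$ is rational, that gives such a bound. Here we understand the bound to be a total computable function of the size of the equations, or more generally of the equations themselves; for an algorithm that may diverge on irrational input, a bound is obtained trivially by search, and nothing is claimed. Given a total bound, Truong's algorithm decides rationality over $\Qbar$, contrary to Corollary \ref{cor:rational}.
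\end{proof}

We have not estimated $d_0$. It is very large, and our method says nothing about varieties of small dimension. We also used the assumption that $p$ is odd throughout.

\begin{question}
What is the least dimension in which rationality over $\Qbar$ is undecidable? Is rationality decidable for threefolds?
\end{question}

\begin{question}
Is isomorphism of finitely generated fields undecidable in characteristic $2$? Is rationality undecidable for varieties over $\Fbar$?
\end{question}

\end{document}
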